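# Sharp Gaussian universality for sums of independent random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare a sum of independent random matrices, each of norm at most $L$, with the Gaussian matrix that has the same mean and covariance. Their $L_p$ norms differ by $O(pL)$, which is optimal. Their largest eigenvalues differ by $(\sigma_*+L)\,\mathrm{polylog}(d)$, where $\sigma_*^2$ is the weak variance and $d$ is the dimension. This is optimal up to the logarithm, and it removes the matrix variance from the known bounds. We also improve the comparison of Cauchy transforms.

## 1. Results

Let $d\ge2$ and
$$X=A+\sum_{i=1}^nS_i,$$
where $A$ is a fixed Hermitian $d\times d$ matrix and the $S_i$ are independent, centered, square-integrable Hermitian matrices. Let $Z$ be the Gaussian Hermitian matrix with the same mean and covariance as $X$. Put
$$\sigma^2=\Big\|\sum_i\mathbb ES_i^2\Big\|,\qquad \sigma_*^2=\sup_{|v|=1}\sum_i\mathbb E\langle v,S_iv\rangle^2,$$
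$$L=\operatorname{ess\,sup}\max_i\|S_i\|,\qquad \bar L=\big(\mathbb E\max_i\|S_i\|^2\big)^{1/2}\le L.$$
We write $\operatorname{tr}=d^{-1}\operatorname{Tr}$, $\|Y\|_p=(\mathbb E\operatorname{tr}|Y|^p)^{1/p}$ and $\lambda=\lambda_{\max}$. The letter $C$ denotes universal constants.

### Previous results

The following bounds are due to Brailovskaya and van Handel [BvH]. Tropp [T1] gave new proofs of versions of them: his Theorems A and B, and the corollary to his Theorem C. For $p\in\mathbb N$ and $\zeta\notin\mathbb R$,
$$\big|\|X\|_{2p}-\|Z\|_{2p}\big|\le C\min\big\{(p^2\sigma^2L)^{1/3}+pL,\ p^2L\big\},\tag{1}$$
$$\big|\mathbb E\operatorname{tr}(\zeta-X)^{-1}-\mathbb E\operatorname{tr}(\zeta-Z)^{-1}\big|\le C\sigma^2L/|\operatorname{Im}\zeta|^4,\tag{2}$$
$$|\mathbb E\lambda(X)-\mathbb E\lambda(Z)|\le C\big((\sigma^2L\log^2d)^{1/3}+\sigma_*\sqrt{\log d}+L\log d\big).\tag{3}$$
Inequality (3) is [BvH, Cor. 2.7]. The same bound holds for the expected Hausdorff distance between the spectra.

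Tropp [T2] improved one side of (3). With $\phi=\mathbb E\lambda(Z-A)$,
$$\mathbb E\lambda(X)-\mathbb E\lambda(Z)\le C\big(\sqrt{\phi L\log d}+\sigma_*\sqrt{\log d}+L\log d\big).\tag{4}$$
Since $\phi+\sigma_*\ge\sigma/C$, this error is still at least of order $\sqrt{\sigma L}$. These are the best general bounds I know. The authors of [BKNPW] announce forthcoming work on universality, but do not state its results.

### New results

**Theorem 1 (moments).** For every real $p\ge3$,
$$\big|\|X\|_p-\|Z\|_p\big|\le CpL .$$

**Theorem 2 (smooth statistics).** If $F\in C^3(\mathbb R)$ and $F'''\in L^1$, then
$$|\mathbb E\operatorname{tr}F(X)-\mathbb E\operatorname{tr}F(Z)|\le12\,\sigma L\,\|F'''\|_{L^1}.$$
In particular, the left side of (2) is at most $36\pi\,\sigma L/|\operatorname{Im}\zeta|^3$.

**Theorem 3 (extreme eigenvalues).** Without any boundedness assumption,
$$\mathbb E\big|\lambda(X)-\mathbb E\lambda(Z)\big|\le C(\sigma_*+\bar L)\log^{16}d .$$
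If $L<\infty$, then for every $t\ge0$,
$$\mathbb P\big\{|\lambda(X)-\mathbb E\lambda(Z)|>C(\sigma_*+L)(\log^{16}d+t^3)\big\}\le2e^{-t}.$$

Negation and Hermitian dilation give the same result for the smallest eigenvalue and for the norm of a rectangular matrix.

Theorem 1 improves both branches of (1). Theorem 2 gains the factor $|\operatorname{Im}\zeta|/\sigma$ over (2). Theorem 3 is two-sided and has no term involving $\sigma$ or $\phi$. For a Wigner matrix with $\pm1$ entries, the errors in (3), (4) and Theorem 3 are of order $d^{1/3}\log^{2/3}d$, $d^{1/4}\log^{1/2}d$ and $\log^{16}d$ respectively.

**Sharpness of Theorem 1.** Take $p\ge12$, $n=\lfloor p/12\rfloor$ and $S_i=L\varepsilon_iI$, where the $\varepsilon_i$ are independent uniform signs. Then $\|X\|_p\le nL$, while $\|Z\|_p\ge L\sqrt{np/e}\ge2nL$.

**Sharpness of Theorem 3.** The term $\sigma_*$ is needed because of the fluctuations of scalar sums. The term $L$ is needed even when $\sigma_*\ll L\ll\sigma$. To see this, let $X$ be the sample covariance matrix of $n$ uniform sign vectors, with $d/n\to\varrho\in(0,1)$. Then $\sigma_*\to0$, $L\to\varrho$ and $\mathbb E\lambda(Z)\to1+2\sqrt\varrho$. By the Bai–Yin law, $\lambda(X)\to1+2\sqrt\varrho+\varrho$.

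**Limitations.** The exponent 16 is not optimized, so (3) and (4) can be better when $\sigma/L$ is only polylogarithmic. Theorem 3 concerns the outer edges of the spectrum and makes no claim about interior gaps.

## 2. The reflection step

Assume $L<\infty$. Draw four independent copies $S_{i,1},\dots,S_{i,4}$ of each $S_i$, and let $\mathcal F$ be the $\sigma$-field they generate. Let $\bar S_i$ be the average of the four copies. With independent uniform indices $a_i\in\{1,2,3,4\}$, put
$$D_i=S_{i,a_i}-\bar S_i,\qquad D=\sum_iD_i,\qquad B=A+\sum_i\bar S_i .$$
Given $\mathcal F$, the $D_i$ are independent and centered. Also $\|D_i\|\le2L$ and $\|D\|_2\le\sigma$. In distribution,
$$B+D\overset d=X,\qquad B-D\overset d=X^{(1)}:=A+\tfrac12\sum_i(S_{i,1}+S_{i,2}+S_{i,3}-S_{i,4}).\tag{5}$$

Iterating gives independent sums $X^{(k)}$ with $4^kn$ summands of norm at most $2^{-k}L$. They all have the mean and covariance of $X$. By the central limit theorem, $X^{(k)}\to Z$ in distribution. All moments are bounded uniformly in $k$, so expectations of continuous functions of polynomial growth also converge.

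In each theorem, the task is therefore to compare $B+D$ with $B-D$.

## 3. Proofs of Theorems 1 and 2

We use Heinävaara's theorem [H, Thm. 1.4]. For Hermitian $Y,T$, there is a positive measure $\mu$ on $\mathbb R^2$ such that
$$\operatorname{tr}(Hf)(xY+yT)=\int f(ax+by)\,d\mu(a,b),\qquad (Hf)(x):=\int_0^1\frac{1-t}tf(xt)\,dt .$$
This holds for all real $x,y$ and all measurable $f$ with $f(t)/t$ locally integrable.

For $T\neq0$, the choice $f=1_{\{|t|>\|T\|\}}$ shows that $|b|\le\|T\|$ almost everywhere. If $f$ is positively homogeneous of degree $q>0$, then
$$\operatorname{tr}f(xY+yT)=q(q+1)\int f(ax+by)\,d\mu .\tag{6}$$
In particular $a,b\in L^q(\mu)$ for every $q>0$, which justifies the differentiations below.

### Proof of Theorem 1

We use a Lindeberg exchange with slightly inflated variance, as Tropp [T2] does for the trace exponential. We claim that
$$M:=\|B-D\|_p\le\|B+D\|_p+CpL .\tag{7}$$
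The proof applies equally with $-D$ in place of $D$. Summing the resulting bounds $Cp2^{-k}L$ over the steps $X^{(k)}\to X^{(k+1)}$ then proves the theorem.

We may assume that $\alpha:=4pL/M$ is below a small universal constant, since otherwise (7) is trivial. Put
$$\Phi(x)=|x|^p+\beta x^2,\qquad\beta=\tfrac1{12}p^4(M/2)^{p-2}\le CM^{p-2}.$$
Fix $Y,T$ with $\|T\|\le2L$, and let $\varphi(t)=\operatorname{tr}\Phi(Y+tT)$. By (6),
$$\varphi''(t)=\int b^2\Big[p^2(p^2-1)|a+tb|^{p-2}+p^4(M/2)^{p-2}\Big]d\mu .$$
We have $|b|\le2L$ and $|x|^{p-3}\le(2/M)\big(|x|^{p-2}+(M/2)^{p-2}\big)$. So $\varphi''$ is locally Lipschitz, with $|\varphi'''|\le\alpha\varphi''$ almost everywhere. Hence
$$e^{-\alpha|t|}\varphi''(0)\le\varphi''(t)\le e^{\alpha|t|}\varphi''(0).$$
With $c=e^{2\alpha}\le3$, Taylor's theorem gives
$$\varphi(-1)+\varphi'(0)\le\varphi(0)+\tfrac12e^\alpha\varphi''(0)\le\varphi(0)+\tfrac12c^2e^{-c\alpha}\varphi''(0)\le\varphi(c)-c\varphi'(0).$$

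The derivative $\varphi'(0)$ is linear in $T$. Condition on $\mathcal F$ and replace $-D_i$ by $cD_i$, one index at a time. The linear terms have mean zero, so
$$\mathbb E\operatorname{tr}\Phi(B-D)\le\mathbb E\operatorname{tr}\Phi(B+cD).$$
The matrices $B$ and $D$ are orthogonal in $L_2$, and so $\|D\|_2\le M$. Therefore
$$M^p\le\|B+cD\|_p^p+\beta(c^2-1)\|D\|_2^2\le\|B+cD\|_p^p+C\alpha M^p .$$
Jensen's inequality gives $\|B\|_p\le\|B+D\|_p$, and hence $\|B+cD\|_p\le(2c-1)\|B+D\|_p$. It follows that $(1-C\alpha)M\le\|B+D\|_p$, which is (7). ∎

### Proof of Theorem 2

Let $\psi(x)=x|x|$. For real $a,b$,
$$\big|\psi(a+b)-\psi(a-b)-4|a|b\big|=2(|b|-|a|)_+^2\le|b|\big(|a+b|+|a-b|-2|a|\big).$$
Integrating this against $\mu$ and using (6) gives
$$\big|\operatorname{tr}[\psi(Y+T)-\psi(Y-T)-4|Y|T]\big|\le3\|T\|\operatorname{tr}\big(|Y+T|+|Y-T|-2|Y|\big).\tag{8}$$

Take independent signs $\theta_i$ with $\mathbb P(\theta_i=1)=t$. Put $Y=B+\sum_i\theta_iD_i$ and $Y_i=Y-\theta_iD_i$. Then
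$$\frac d{dt}\mathbb E\operatorname{tr}\psi(Y)=\sum_i\mathbb E\operatorname{tr}[\psi(Y_i+D_i)-\psi(Y_i-D_i)].$$
Since $\mathbb E\operatorname{tr}(|Y_i|D_i)=0$, inequality (8) bounds the modulus of this derivative by $6L(\Delta_++\Delta_-)$, where
$$\Delta_\pm=\sum_i\mathbb E\operatorname{tr}\big(|Y_i\pm D_i|-|Y_i|\big).$$
The matrix $\operatorname{sgn}Y$ is a subgradient of $\operatorname{tr}|\cdot|$ at $Y$. By this and Cauchy–Schwarz,
$$t\Delta_+=\mathbb E\sum_{i:\theta_i=1}\operatorname{tr}\big(|Y|-|Y-D_i|\big)\le\mathbb E\operatorname{tr}\Big[\operatorname{sgn}(Y)\sum_{i:\theta_i=1}D_i\Big]\le\sqrt t\,\sigma .$$
Likewise $\Delta_-\le\sigma/\sqrt{1-t}$. Integrating in $t$, one reflection step changes $\mathbb E\operatorname{tr}\psi$ by at most $24\sigma L$.

Now sum over the steps and shift $A$ by a scalar. For every real $c$,
$$|\mathbb E\operatorname{tr}\psi(X-c)-\mathbb E\operatorname{tr}\psi(Z-c)|\le48\sigma L .$$
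Taylor's formula gives, for a quadratic polynomial $P$,
$$F(x)=P(x)+\tfrac14\int F'''(c)\big[\psi(x-c)+\operatorname{sgn}(c)(x-c)^2\big]\,dc .$$
Quadratic polynomials have the same expected trace at $X$ and at $Z$, so the first claim follows. For $F(x)=(\zeta-x)^{-1}$ we have $\|F'''\|_{L^1}=3\pi/|\operatorname{Im}\zeta|^3$. ∎

## 4. Concentration of the largest eigenvalue

The rest of the paper proves Theorem 3. Put $N=3nd$ and $\Lambda=\log N$. For a family $T=(T_i)$ of Hermitian matrices, define the norm
$$w(T)=\sup_{|v|=1}\Big(\sum_i\langle v,T_iv\rangle^2\Big)^{1/2}\ \ge\ \max_i\|T_i\|.$$
Averaging over the complex unit sphere gives
$$\sum_i\operatorname{Tr}T_i^2\le2d^2w(T)^2,\qquad\sigma^2\le\sum_i\mathbb E\operatorname{Tr}S_i^2\le2d^2\sigma_*^2.\tag{9}$$
Combining (3) with (9) disposes of very small summands:
$$\sigma_*\le\kappa\ \text{ and }\ L\le\kappa/d^2\quad\Longrightarrow\quad|\mathbb E\lambda(X)-\mathbb E\lambda(Z)|\le C\kappa\log d.\tag{10}$$

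The first estimate in the next lemma is of a type familiar from restricted isometry theory (Rudelson–Vershynin, Y.-K. Liu). Our proof combines two standard devices, matrix multiplicative weights and sample compression.

**Lemma 4.** For $t\ge2$,
$$(\mathbb E\,w(S)^t)^{1/t}\le C\big(\Lambda^{1/2}\sigma_*+(\Lambda^{3/2}+t^{1/2})L\big),\tag{11}$$
$$\mathbb P\big\{|\lambda(X)-\mathbb E\lambda(X)|>C(t^{1/2}\Lambda^{3/2}+t)(\sigma_*+L)\big\}\le e^{-t}.\tag{12}$$

*Proof.* Normalize $L=1$ and fix $\epsilon\in(0,1]$. For a finite sequence $\mathbf j=(j_1,\dots,j_k)$ of indices, put
$$E_{\mathbf j}=\exp\Big(\frac\epsilon4\sum_{l\le k}S_{j_l}\Big),\qquad\rho_{\mathbf j}=E_{\mathbf j}/\operatorname{Tr}E_{\mathbf j}.$$
Given a unit vector $v$, let $J=\{i:\langle v,S_iv\rangle\ge\epsilon\}$. Start with the empty sequence. As long as some $j\in J$ has $\operatorname{Tr}\rho_{\mathbf j}S_j<\epsilon/2$, append it.

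By the Golden–Thompson inequality and $e^x\le1+x+x^2$ for $|x|\le1$, each step multiplies $\operatorname{Tr}E_{\mathbf j}$ by at most $1+3\epsilon^2/16$. On the other hand, testing against $v$ gives $\operatorname{Tr}E_{\mathbf j}\ge e^{k\epsilon^2/4}$ after $k$ steps. So the procedure stops within $k_\epsilon=16\epsilon^{-2}\log d$ steps. At that point $|J|\le k_\epsilon+n_{\mathbf j}$, where
$$n_{\mathbf j}=\#\{i\notin\mathbf j:\operatorname{Tr}\rho_{\mathbf j}S_i\ge\epsilon/2\}.$$

Fix $\mathbf j$ and condition on the summands it lists. Then $n_{\mathbf j}$ is a sum of independent indicators. By Chebyshev's inequality its mean is at most $4\sigma_*^2/\epsilon^2$, so $\mathbb Ee^{n_{\mathbf j}}\le e^{8\sigma_*^2/\epsilon^2}$.

There are at most $(n+1)^{k_\epsilon}$ sequences to consider. Hence $n_\epsilon:=\sup_v|J|$ satisfies
$$\mathbb Ee^{n_\epsilon}\le\exp\big(C(\sigma_*^2+\Lambda^2)/\epsilon^2\big),\qquad\text{and so}\qquad\|n_\epsilon\|_{L^{t/2}}\le C\big((\sigma_*^2+\Lambda^2)/\epsilon^2+t\big).$$
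Define $n_\epsilon^-$ in the same way for $-S$. Then
$$w(S)^2\le1+4\sum_\epsilon\epsilon^2(n_\epsilon+n_\epsilon^-),$$
where the sum runs over $\epsilon=2^{-j}$ with $0\le j\le\lceil\frac12\log_2n\rceil$. This proves (11).

For (12), let $X_i'$ be $X$ with $S_i$ resampled, and put
$$V^+=\sum_i\mathbb E\big[(\lambda(X)-\lambda(X_i'))_+^2\,\big|\,S\big].$$
Testing against a top eigenvector of $X$ gives $V^+\le w(S)^2+\sigma_*^2$. Since all increments are at most $2L$, Theorems 2 and 4 of [BBLM] give
$$\|\lambda(X)-\mathbb E\lambda(X)\|_{L^t}\le C\big(\sqrt t\,\|\sqrt{V^+}\|_{L^t}+tL\big).$$
Now apply (11) and Markov's inequality. ∎

## 5. A Harnack inequality for the spectral edge

This section contains the main idea. Let $J_0,J_1$ be real symmetric $q\times q$ matrices of norm at most 1. Let $e_1$ be the first basis vector, and assume
$$\langle e_1,J_0e_1\rangle=0,\qquad J_1e_1=0 .$$
For real $s$, let $\xi_i(s)$ be independent variables whose law is the spectral measure of $J(s)=J_0+sJ_1$ at $e_1$. They have mean zero and variance $a^2$, where $a=|J_0e_1|$ does not depend on $s$. For fixed Hermitian $A,T_1,\dots,T_n$, put
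$$X_s=A+\sum_i\xi_i(s)T_i,\qquad f(s)=\mathbb E\lambda(X_s).$$

**Proposition 5.** $\ |f(1)-f(0)|\le C\Lambda^{12}\big(\max_i\|T_i\|+a\,w(T)\big)$.

We will represent $X_s$ by a deterministic operator that is affine in $s$. Such representations are classical; see [BKNPW] for their use in matrix concentration. The top eigenvalue of this operator is convex in $s$, but it is determined by rare configurations. We show that the typical value $f(s)$ keeps an approximate form of convexity. Since $f$ is bounded, this forces it to be nearly constant near 0.

By scaling, assume $\|T_i\|\le1$ and $a\,w(T)\le1$. The function $f$ is continuous. By Jensen's inequality and (9),
$$\lambda(A)\le f(s)\le\lambda(A)+2d\qquad\text{for all }s.\tag{13}$$

**Lemma 6 (Harnack inequality).** Let $\rho\ge1$, $h>0$ and $I=[s_0-3h,s_0+3h]\subset[-\rho,\rho]$. Let $\ell$ be an affine function with $\ell\ge f$ on $I$. If $|s_1-s_0|\le h$, then
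$$(\ell-f)(s_0)\le C_1\Lambda^4\big[(\ell-f)(s_1)+\Lambda^3\rho\big],$$
where $C_1\ge1$ is universal.

*Proof.* Let $m$ be the least even integer above $C_0\Lambda$, where $C_0$ is a large universal constant. Put
$$r=m^2,\qquad\gamma=e^{-m^2},\qquad\delta=2^{-m},\qquad\eta=(\ell-f)(s_1)+C'm^3\rho .$$
By (12), we can choose the universal constant $C'$ so that $\eta\ge8\rho(m+2)$ and
$$\mathbb P\{|\lambda(X_s)-f(s)|>\eta/2\}\le e^{-4m^3}\qquad(s\in I).\tag{14}$$
It suffices to show that $(\ell-f)(s_0)<5r^2\eta$.

**Step 1: the operator.** Give $M_d$ the inner product $\operatorname{tr}(U^*V)$, and let matrices act on it by left multiplication. On $M_d\otimes(\mathbb C^q)^{\otimes n}$, put
$$H_s=A\otimes1+\sum_iT_i\otimes J(s)^{(i)},\qquad\Omega=I_d\otimes e_1^{\otimes n},$$
where $J(s)^{(i)}$ acts on the $i$th factor. For $y\in[-1,1]$ and $s=s_0+3hy$, write
$$M(y)=\big(\ell(s)+\eta-H_s\big)/\eta=M(0)-yW .$$
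By (13), $\ell(s_1\pm2h)\ge\lambda(A)$ and $\ell(s_1)\le\lambda(A)+2d+\eta$. Thus $2h|\ell'|\le2d+\eta$, and
$$\|W\|\le3h(n+|\ell'|)/\eta\le n+3d+2\le2N .$$

Fix $y$, and choose an orthonormal eigenbasis of $J(s)$, with eigenvalues $x_1,\dots,x_q\in[-2\rho,2\rho]$. The space splits into blocks indexed by $\omega\in\{1,\dots,q\}^n$, with three properties:

- On block $\omega$, the operator $H_s$ acts as $X_s(\omega)=A+\sum_ix_{\omega_i}T_i$.
- The component of $\Omega$ in block $\omega$ is $c_\omega I_d$. Under the probabilities $|c_\omega|^2$, the matrix $X_s(\omega)$ has the law of $X_s$.
- The operator $W$ connects only blocks that differ in at most one coordinate. Between such blocks, $\lambda(X_s(\omega))$ changes by at most $4\rho$.

Call $\omega$ *typical* if $|\lambda(X_s(\omega))-f(s)|\le\eta/2$. Let $\Omega'$ be the projection of $\Omega$ onto the typical blocks. By (14), $|\Omega-\Omega'|\le e^{-2m^3}$.

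Let $\mathcal G$ be the sum of the blocks with $\lambda(X_s(\omega))\le f(s)+\eta$. Then
$$M(y)\succeq(\ell-f)(s)/\eta\ge0\quad\text{on }\mathcal G.\tag{15}$$
Since $4\rho(m+2)\le\eta/2$, any product of functions of $M(y)$ and at most $m+2$ factors $W$ maps $\Omega'$ into $\mathcal G$.

Let $R_z$ be the inverse of $z+M(y)$ on $\mathcal G$, extended by zero, and put
$$c_j(y,z)=\langle\Omega',R_z(WR_z)^j\Omega'\rangle .$$
For real $z\ge1$ we have $0\preceq R_z\preceq1$. Therefore
$$c_0(y,z)\le1,\qquad c_j(y,z)\ge0\quad\text{for even }j.\tag{16}$$
The objects $\Omega'$ and $\mathcal G$ depend on $y$, but we never differentiate them.

**Step 2: even derivatives are almost nonnegative.** For real $z\ge1$, define the smooth function
$$g_z(y)=\operatorname{Re}\langle\Omega,R\,\Omega\rangle,\qquad R=(z+\mathrm i\gamma+M(y))^{-1}.$$
Then $g_z^{(j)}(y)/j!=\operatorname{Re}\langle\Omega,R(WR)^j\Omega\rangle$.

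For $j\le m+2$, make three replacements in this formula. First replace $\Omega$ by $\Omega'$, using $\|R\|\le1/\gamma$. Next replace $R$ by $R_{z+\mathrm i\gamma}$, which changes nothing by Step 1. Finally replace $R_{z+\mathrm i\gamma}$ by $R_z$, using $\|R_{z+\mathrm i\gamma}-R_z\|\le\gamma$. For large $C_0$ we have $(2N)^{m+2}\le e^{m^2/4}$, so
$$\Big|\frac{g_z^{(j)}(y)}{j!}-c_j(y,z)\Big|\le\big(2e^{-2m^3}\gamma^{-j-1}+(j+1)\gamma\big)(2N)^j\le\delta .\tag{17}$$
By (16) and (17), on $[-1,1]$ we have $g_z\le1+\delta$, and $g_z^{(j)}/j!\ge-\delta$ for even $j\le m+2$.

We now use a classical argument of S. Bernstein. For $|y|\le\frac13$, expand $\frac12[g_z(y+\frac23)+g_z(y-\frac23)]$ about $y$, with a Lagrange remainder of order $m+2$. The odd terms cancel, and the even term of order $j$ is at least $-\delta(2/3)^j$. Hence $(2/3)^mg_z^{(m)}(y)/m!\le1+3\delta$, and so
$$|g_z^{(m)}(y)|/m!\le2\,(3/2)^m\qquad(|y|\le\tfrac13).\tag{18}$$

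**Step 3: a test function.** Let
$$\chi(x)=\prod_{k=1}^r\frac{k^2}{x+k^2}=\sum_{k=1}^r\frac{b_k}{x+k^2},\qquad|b_k|=\frac{2k^2(r!)^2}{(r-k)!\,(r+k)!}\le2k^2 .$$
Put $u=\sum_kb_kg_{k^2}$, and note that $\sum_k|b_k|\le2r^3$. Let $y_1\in[-\frac13,\frac13]$ correspond to $s_1$. Taylor's theorem and (18) give
$$|u(y_1)|\le\sum_{j<m}|u^{(j)}(0)|/j!+4r^3\delta .\tag{19}$$

Suppose, for a contradiction, that $(\ell-f)(s_0)\ge5r^2\eta$. By (15), the function $z\mapsto c_j(0,z)$ is analytic near the disc $|z|\le4r^2$, and it is bounded there by $(2N)^j$. On the boundary circle, $|\chi(-z)|\le3^{-r}$. The residue theorem gives, for $j<m$,
$$\Big|\sum_kb_kc_j(0,k^2)\Big|=\frac1{2\pi}\Big|\oint_{|z|=4r^2}\chi(-z)c_j(0,z)\,dz\Big|\le4r^23^{-r}(2N)^j\le\delta .$$
With (17) and (19), this yields $|u(y_1)|\le(3m+4)r^3\delta$.

On the other hand, on each typical block at $y_1$, the matrix representing $M(y_1)$ is positive semidefinite and has an eigenvalue at most 3. The function $\chi$ is positive and decreasing on $[0,\infty)$, and $\chi(3)\ge e^{-\pi^2/2}\ge e^{-5}$. So (17) gives
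$$u(y_1)\ge\sum_kb_kc_0(y_1,k^2)-2r^3\delta\ge\frac{e^{-5}}{2d}-2r^3\delta .$$
Together these bounds give $e^{-5}/(2d)\le(3m+6)m^62^{-m}$, which is false when $C_0$ is large. ∎

*Proof of Proposition 5.* Put $\Gamma=C_1\Lambda^7$. On $[-8d,8d]$, define
$$b(s)=200\,\Gamma\,|s|\log(8ed/|s|),\qquad b(0)=0 .$$
Then $b(s)\ge|s|$, and $b''(s)=-200\Gamma/|s|$ for $s\ne0$. Let $s_1$ maximize $f-b$ on this interval. By (13), $|s_1|\le b(s_1)\le f(s_1)-f(0)\le2d$.

Suppose that $s_1\ge1$. Take $h=s_1/4$ and $s_0=s_1+h$, so that $I=[s_1/2,2s_1]$. Put $\ell(s)=f(s_1)+b'(s_1)(s-s_1)$. By the maximality of $s_1$, for $s\in I$,
$$(\ell-f)(s)\ge b(s_1)+b'(s_1)(s-s_1)-b(s)\ge\frac{50\Gamma}{s_1}(s-s_1)^2 .$$
Thus $\ell\ge f$ on $I$, and $(\ell-f)(s_0)>3\Gamma s_1$. But Lemma 6 with $\rho=2s_1$ gives $(\ell-f)(s_0)\le2\Gamma s_1$, a contradiction. The case $s_1\le-1$ is symmetric.

Hence $|s_1|<1$. The constant $\ell=f(s_1)+\max_{[-7,7]}b$ dominates $f$ on $[-7,7]$, and $\ell-f(s_1)\le C\Lambda^8$. Apply Lemma 6 with $h=2$, $\rho=7$ and $s_0\in\{0,1\}$. It shows that both $f(0)$ and $f(1)$ lie in $[\ell-C\Lambda^{12},\ell]$. ∎

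## 6. Proof of Theorem 3

Below, the letters $\varepsilon$ denote independent uniform signs, and $g$ and $x$ denote independent standard Gaussians. The $E_{jk}$ are matrix units.

**Lemma 7.** For fixed Hermitian $A,T_1,\dots,T_n$,
$$\Big|\mathbb E\lambda\Big(A+\sum_i\varepsilon_iT_i\Big)-\mathbb E\lambda\Big(A+\sum_ig_iT_i\Big)\Big|\le C\Lambda^{13}w(T).$$

*Proof.* Take $q=3$, $J_0=E_{12}+E_{21}$ and $J_1=E_{23}+E_{32}$. Then $\xi(0)$ is a uniform sign, and $\xi(1)\overset d=(\varepsilon+\varepsilon')/\sqrt2$. By Proposition 5, we may replace each $T_i$ by two copies of $T_i/\sqrt2$ at cost $C\Lambda^{12}w(T)$. This leaves $w$ and the Gaussian model unchanged.

Repeat this $\lceil4\log_2d\rceil$ times. Throughout, $\Lambda$ grows by at most a constant factor. The coefficients then have norm at most $w(T)/d^2$, and (10) finishes the proof. ∎

**Lemma 8.** Let $D=\sum_{i\le n}(\varepsilon_iT_i+\varepsilon_i'U_i+\varepsilon_i\varepsilon_i'V_i)$, with fixed Hermitian coefficients. For every fixed Hermitian $A$,
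$$|\mathbb E\lambda(A+D)-\mathbb E\lambda(A-D)|\le C\Lambda^{27/2}\max\{w(T),w(U),w(V)\}.$$

*Proof.* Normalize the maximum to be 1. Write $Y\approx Y'$ if
$$|\mathbb E\lambda(A+\theta Y)-\mathbb E\lambda(A+\theta Y')|\le C\Lambda^{27/2}\qquad\text{for }\theta=\pm1 .$$
It suffices to connect $D$, in a bounded number of such steps, to a random matrix with a symmetric law.

**Step 1: passing to an infinitely divisible law.** Apply Lemma 7 to $\varepsilon$, conditionally on $\varepsilon'$. Then apply it to $\varepsilon'$, conditionally on the new Gaussians $g$. The two coefficient families have $w$-norms at most $2$ and $1+\max_i|g_i|$. Since $\mathbb E\max_i|g_i|\le C\Lambda^{1/2}$,
$$D\approx\sum_i(g_iT_i+g_i'U_i+g_ig_i'V_i)=\sum_{j\le2n}\big[x_jP_j+(x_j^2-1)Q_j\big].$$
Here the triples $(x_j,P_j,Q_j)$ run over
$$\Big(\frac{g_i\pm g_i'}{\sqrt2},\ \frac{T_i\pm U_i}{\sqrt2},\ \pm\frac{V_i}2\Big).$$
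The $x_j$ are independent standard Gaussians, $w(P)^2\le2$ and $w(Q)\le1$. Now condition on the $|x_j|$ and apply Lemma 7 to the signs of the $x_j$. This gives
$$D\approx D':=\sum_j\big[|x_j|g_jP_j+(x_j^2-1)Q_j\big].$$

Let $K=N^4$. For $j\le2n$ and $k\le K^2$, let $\tau_{jk}$ be independent gamma variables with shape $1/(2K)$ and scale 2. Put
$$\zeta_{jk}=\big(\sqrt{\tau_{jk}}\,g_{jk},\ \tau_{jk}-1/K\big)\in\mathbb R^2,\qquad F_{jk}=\zeta_{jk}^{(1)}P_j+\zeta_{jk}^{(2)}Q_j .$$
A sum of $K$ of the vectors $\zeta_{jk}$ has the law of $(|x|g,\,x^2-1)$. Hence $D'\overset d=\sum_j\sum_{k\le K}F_{jk}$. The vectors $\zeta_{jk}$ are centered, and
$$\mathbb E|\zeta_{jk}|^2=3/K,\qquad\mathbb E|\zeta_{jk}|^4\le C/K,\qquad\mathbb Ee^{|\zeta_{jk}|/C}\le C .\tag{20}$$
By (9), $\sum_j\mathbb E\operatorname{Tr}F_{j1}^2\le Cd^2/K$.

**Step 2: thinning.** Let $\beta_{jk}$ be independent Bernoulli variables with mean $1/K$, and put $m_j=\sum_k\beta_{jk}$. Then
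$$\sum_{j,k}\beta_{jk}F_{jk}\overset d=\sum_j\sum_{k\le m_j}F_{jk},\qquad\mathbb E|m_j-K|\le\sqrt K .$$
The second sum differs from $\sum_j\sum_{k\le K}F_{jk}$ by a matrix whose expected squared Hilbert–Schmidt norm is at most $Cd^2/\sqrt K\le C$. Likewise $\mathbb E\operatorname{Tr}(K^{-1}\sum_{j,k}F_{jk})^2\le Cd^2/K\le C$. Therefore
$$D'\approx D'':=\sum_{j,k}(\beta_{jk}-1/K)F_{jk}.$$

**Step 3: removing the skewness.** Take $q=2$ and
$$a^2=K^{-1}(1-K^{-1}),\qquad J_0=a(E_{12}+E_{21}),\qquad J_1=(1-2/K)E_{22}.$$
The eigenvalues of $J(1)$ are $1-1/K$ and $-1/K$. Since $\xi(1)$ is centered, it has the law of $\beta_{jk}-1/K$. Also $\xi(0)\overset d=a\varepsilon$.

Apply Proposition 5 conditionally on the $\zeta_{jk}$. It replaces $D''$ by $\sum_{j,k}a\varepsilon_{jk}F_{jk}$, whose law is symmetric. The cost is at most
$$C\Lambda^{12}\,\mathbb E\big[\max_{j,k}\|F_{jk}\|+a\,w(F)\big].$$
By (20), $\mathbb E\max_{j,k}\|F_{jk}\|\le C\Lambda$. By Cauchy–Schwarz,
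$$a^2w(F)^2\le3\max_j\Theta_j,\qquad\Theta_j=K^{-1}\sum_k|\zeta_{jk}|^2 .$$
Each $\Theta_j$ has mean 3 and variance at most $C/K$, so $\mathbb E\max_j\Theta_j\le3+\sqrt{Cn/K}\le C$. The cost is therefore at most $C\Lambda^{13}$. ∎

### Bounded summands

Return to the reflection step, and condition on $\mathcal F$. Identify the four values of $a_i$ with the pairs $(\varepsilon_i,\varepsilon_i')$. Fourier expansion on $\{\pm1\}^2$ gives
$$D_i=\varepsilon_iT_i+\varepsilon_i'U_i+\varepsilon_i\varepsilon_i'V_i,$$
where each coefficient has the form $\frac14\sum_l\pm S_{i,l}$. So $w(T)$, $w(U)$ and $w(V)$ are all at most $\frac14\sum_lw(S_{\cdot,l})$. By (5), Lemma 8 and (11),
$$|\mathbb E\lambda(X)-\mathbb E\lambda(X^{(1)})|\le C\big(\Lambda^{14}\sigma_*+\Lambda^{15}L\big).$$
Iterate this $\lceil2\log_2d\rceil$ times. Each step preserves $\sigma_*$ and halves $L$, and $\Lambda$ grows by at most a constant factor overall. Then (10) applies, and we obtain
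$$|\mathbb E\lambda(X)-\mathbb E\lambda(Z)|\le C(\sigma_*+L)\log^{15}(3nd).\tag{21}$$

### Removing the dependence on $n$ and the boundedness assumption

Let $\kappa=\sigma_*+\bar L$, which we may assume is positive.

**Grouping.** Each summand with $\mathbb E\operatorname{Tr}S_i^2\ge\kappa^2$ forms its own group. Collect the others greedily into groups whose total $\sum\mathbb E\operatorname{Tr}S_i^2$ lies in $[\kappa^2,2\kappa^2]$, with at most one smaller group left over. By (9), there are at most $2d^2+1$ groups. Their sums $G_k$ are independent and centered, and $\|\mathbb EG_k^2\|\le2\kappa^2$.

By [T3, Thm. I], a centered independent sum $Y$ of dimension $d'\ge2$ satisfies
$$(\mathbb E\|Y\|^2)^{1/2}\le C\big(\sigma(Y)\sqrt{\log d'}+\bar L(Y)\log d'\big).$$
Applying this to the block-diagonal matrix $\bigoplus_kG_k$ gives
$$\big(\mathbb E\max_k\|G_k\|^2\big)^{1/2}\le\nu:=C\kappa\log d .$$

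**Truncation.** Let $\tau\ge2\nu$, so that $\mathbb P\{\max_k\|G_k\|\le\tau\}\ge\frac34$. Consider the disjoint events on which $G_k$ alone has norm above $\tau$. By independence,
$$\tfrac34\sum_k\mathbb E\|G_k\|^21_{\{\|G_k\|>\tau\}}\le\nu^2,\qquad\text{and hence}\qquad\sum_k\mathbb E\|G_k\|1_{\{\|G_k\|>\tau\}}\le\nu .\tag{22}$$
Put
$$X'=A+\sum_k\big(G_k1_{\{\|G_k\|\le\tau\}}-\mathbb EG_k1_{\{\|G_k\|\le\tau\}}\big).$$
This sum has at most $2d^2+1$ terms, with $L(X')\le2\tau$ and $\sigma_*(X')\le\sigma_*$. By (22), $\mathbb E\|X-X'\|\le2\nu$. On the event that no group is truncated, $\|X-X'\|\le\nu$.

Let $(Z',Z'')$ be jointly Gaussian, with the mean and covariance of $(X',X-X')$. Then $Z'$ is the Gaussian model of $X'$, and $Z'+Z''\overset d=Z$. The noncommutative Khintchine inequality and (22) give
$$\mathbb E\|Z''\|\le C\|\mathbb E(Z'')^2\|^{1/2}\sqrt{\log d}\le C\nu\sqrt{\log d}.$$

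**The expectation bound.** Take $\tau=2\nu$, and apply (21) and (12) to $X'$. This yields
$$\mathbb E|\lambda(X)-\mathbb E\lambda(Z)|\le C\nu\log^{15}d\le C\kappa\log^{16}d .$$

**The tail bound.** We may assume $t\ge3\log d$. Take $\tau=C(\sigma_*+L)t$, with $C$ large enough that $\tau\ge2\nu$. The matrix Bernstein inequality, applied to $\bigoplus_kG_k$, shows that no group is truncated with probability at least $1-e^{-t}$. By (12), with probability at least $1-e^{-t}$,
$$|\lambda(X')-\mathbb E\lambda(X')|\le C(\sigma_*+L)t^3 .$$
When both events hold, $|\lambda(X)-\mathbb E\lambda(X)|\le C(\sigma_*+L)t^3+3\nu$. Combining this with the expectation bound completes the proof of Theorem 3. ∎
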